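\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,cite}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\dist}{{\rm dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\argmin}{argmin}

\title{\bf Linearly Constrained Nonconvex Minimization Stays Hard\\ under Random Perturbation of the Objective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the task of computing a stationary point of a smooth nonconvex function over a polytope. Error bound arguments often give linear convergence for generic data, but only after a burn-in period of unknown length. This suggests that a randomly perturbed problem can be solved to accuracy $\epsilon$ at a cost polynomial in its size, the inverse noise level and $\log(1/\epsilon)$. We prove two lower bounds that rule this out for all randomized algorithms.

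First, suppose the gradient is Lipschitz continuous and a Gaussian linear term is added to the objective. For every $\gamma>0$, finding an $\epsilon$-stationary solution still requires $\epsilon^{-2+\gamma}$ gradient evaluations, even when the dimension and the inverse noise level are polylogarithmic in $1/\epsilon$. The exponent $2$ is optimal. Second, computing a KKT point of a quadratic program over a polytope is hard for the class $\mathsf{UEOPL}$, even after every linear and quadratic coefficient of the objective receives Gaussian noise of inverse polynomial size. Under cryptographic assumptions, this problem therefore has no smoothed polynomial-time algorithm, although it has a fully polynomial approximation scheme. The proofs use a counter that tolerates relative errors and an averaging device that turns absolute noise into relative noise.
\end{abstract}

\section{Introduction}
We study the linearly constrained problem
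\begin{equation}\label{P}
\begin{array}{ll}
\mbox{minimize}& f(x)\\[3pt]
\mbox{subject to}& Ax=b,\ x\in P=[0,1]^n,
\end{array}
\end{equation}
where $f$ has a Lipschitz continuous gradient and need not be convex. Zhang and Luo \cite{ZL} showed that a smoothed proximal ADMM finds an $\epsilon$-stationary solution of \eqref{P} in $\mathcal{O}(1/\epsilon^2)$ iterations. For quadratic $f$ they proved linear convergence from some iteration $t_{\max}$ on, and left an explicit estimate of $t_{\max}$ to future work. They justified their strict complementarity assumption by showing that it holds almost surely when $b$ and the linear term of $f$ are random. The sequel \cite{ZL2} made the constant in the $\mathcal{O}(1/\epsilon^2)$ bound explicit. A basic question remains behind these results: \emph{once the data are randomly perturbed, can a stationary point be computed at a cost polynomial in $\log(1/\epsilon)$, burn-in included?}

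In the worst case the answer is no. First-order methods need $\Omega(1/\epsilon^2)$ gradients \cite{CDHS,LLX}, and computing a KKT point of a quadratic program is $\mathsf{CLS}$-complete \cite{FGHS} (see \cite{DFI} for programs with polynomially bounded coefficients). These results do not cover perturbations that are much larger than $\epsilon$, and there are good reasons to expect such perturbations to help. A generic linear term makes the critical points of a semialgebraic problem nondegenerate \cite{DIL}. The simplex method has polynomial smoothed complexity \cite{ST}. A binary optimization problem with a pseudo-polynomial algorithm has a smoothed polynomial one \cite{BV}, and KKT points of quadratic programs do admit a fully polynomial approximation scheme \cite{Ye}. Perturbation also makes local max-cut and other hard local search problems solvable in polynomial or quasi-polynomial time \cite{ABPW,CGVYZ,GGM}.

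Negative results are scarce. Some concern a single algorithm \cite{MS}. Nash equilibria remain hard for all algorithms after perturbation \cite{CDT,BBHR}, because a solution of the perturbed game approximately solves the original game, and that approximation is already hard. This route is closed for \eqref{P}, where gradient projection reaches inverse polynomial accuracy in polynomial time.

In this paper we answer the question in the negative for perturbations of the objective. Theorem~\ref{th:oracle} shows that the exponent $2$ in the bound $\mathcal{O}(1/\epsilon^2)$ is optimal even after a Gaussian linear perturbation that is exponentially larger than $\epsilon$. Theorem~\ref{th:qp} reduces worst-case instances of the class $\mathsf{UEOPL}$ to quadratic programs whose entire objective is perturbed. To our knowledge, these are the first superpolynomial smoothed lower bounds for stationary points that apply to all algorithms.

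The proofs have two steps. We first build a hard function whose variables have exponentially different weights, and which stays hard when each partial derivative is changed by a small fraction of the weight of its own variable. We then represent each of these variables by an average of rapidly oscillating functions of many coordinates. A large perturbation only randomizes the phases of the oscillations. By the law of large numbers, its effect on each variable is small relative to the weight of that variable.

Several ingredients come from earlier work. Hidden lines were embedded in continuous local search in \cite{HY}, and checkpoints along a line appear in \cite{Bennett,AKV}. Circuits are simulated with geometrically decreasing weights in \cite{FGHS}, and replication is used against noise in \cite{BBHR}. The polyhedral model of a parabola follows \cite{BTN,Yar,BHH}.

\section{Preliminaries}
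\subsection{Notation}
\begin{itemize}
\item $\|\cdot\|$ is the Euclidean or spectral norm, and $\one$ is the vector of ones.
\item $N_P(x)$ is the normal cone of $P$ at $x$.
\item The \emph{rounding} of $q\in\R^m$ is the Boolean vector with a one wherever $q_i>1/2$.
\item $D(q,q')=\sum_i(q_i+q_i'-2q_iq_i')$ is the multilinear extension of the Hamming distance.
\end{itemize}
We often use the following fact. Let $H$ be strongly convex with modulus $1/2$ on a closed convex set, with minimizer $y^\circ$. If $y$ minimizes $H+h$ on that set and $h$ is $L$-Lipschitz, then $\frac14\|y-y^\circ\|^2\le h(y^\circ)-h(y)$, and so
\begin{equation}\label{stab}
\|y-y^\circ\|\le 4L.
\end{equation}

\subsection{Stationary solutions and the perturbation model}
We use the notion of stationarity of \cite{ZL}. Every KKT point satisfies it.
\begin{definition}
A point $x\in P$ is an $\epsilon$-solution of \eqref{P} if $\|Ax-b\|\le\epsilon$ and, for some multiplier $\lambda$, $\dist(0,\nabla f(x)+A^T\lambda+N_P(x))\le\epsilon$.
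\end{definition}
Let $g\in\R^n$ be standard Gaussian. Let $W$ be an independent symmetric matrix whose entries on and above the diagonal are independent standard Gaussians. A \emph{$\sigma$-perturbed quadratic program} is problem \eqref{P} with
\begin{equation}\label{model}
f(x)=\tfrac12x^T(\bar Q+\sigma W)x+(\bar r+\sigma g)^Tx,
\end{equation}
where $A,b,\bar Q,\bar r$ are rational, the problem is feasible, and the entries of $\bar Q$ and $\bar r$ lie in $[-1,1]$.

\subsection{A search problem}
Let $T$ be a power of two. A \emph{line} consists of a set of \emph{keys} in $\{0,1\}^m$, a map $S:\{0,1\}^m\to\{0,1\}^m$, and a key $u^0$ with label $0$. The \emph{label} of a key is the number in $\{0,\dots,T-1\}$ written in its first $\log_2T$ bits.
\begin{definition}\label{def:line}
A solution of a line is one of the following:
\begin{enumerate}
\item[\rm(i)] a key with label $T-1$;
\item[\rm(ii)] a key $u$ with label $t<T-1$ such that $S(u)$ is not a key with label $t+1$;
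\item[\rm(iii)] two different keys with the same label.
\end{enumerate}
{\sc Line} is the problem of finding a solution when $S$ and the set of keys are given by Boolean circuits.
\end{definition}
We may assume that the keys are the satisfying assignments of a 3-CNF formula. Indeed, we can append to each key the uniquely determined gate values of the circuit that accepts it.

The $\mathsf{UEOPL}$-complete problem {\sc UniqueForwardEOPL+1} of \cite{FGMS} reduces to {\sc Line}, by using the potential of a vertex as its label. An algorithm for {\sc Line} therefore solves P-matrix linear complementarity problems, simple stochastic games and parity games \cite{FGMS}. It also solves {\sc Sink-of-Verifiable-Line} \cite{AKV}, which is hard if subexponentially secure indistinguishability obfuscation and one-way functions exist \cite{BPR}.

\subsection{Main results}
The first theorem is unconditional and needs no equality constraints.
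\begin{theorem}\label{th:oracle}
For every $\gamma>0$ there is a constant $C$ such that the following holds for all sufficiently small $\epsilon$. There are $n\le\log^C(1/\epsilon)$ and a finite family of functions on $[0,1]^n$, with $9$-Lipschitz gradients and partial derivatives bounded by $2$, that has this property. Draw $\bar f$ uniformly from the family and let
$$f(x)=\bar f(x)+\tfrac1n\,g^Tx .$$
Then any randomized algorithm that knows $g$ and evaluates $(f,\nabla f)$ at most $\epsilon^{-2+\gamma}$ times returns an $\epsilon$-solution with probability at most $1/10$.
\end{theorem}
Gradient projection solves these instances in $\mathcal{O}(n/\epsilon^2)$ steps, so the exponent cannot be increased.

\begin{theorem}\label{th:qp}
From an instance of {\sc Line} one can compute in polynomial time data $A,b,\bar Q,\bar r$, a noise level $\sigma\ge n^{-4}$ and a rational $\epsilon>0$ with the following property. With probability at least $9/10$ over $(W,g)$, every $\epsilon$-solution of the $\sigma$-perturbed quadratic program yields a solution of the instance, by a fixed polynomial-time procedure.
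\end{theorem}

\begin{corollary}
Suppose a randomized algorithm finds an $\epsilon$-solution of every $\sigma$-perturbed quadratic program, with probability at least $1/2$ over the noise and its own coins, in time polynomial in the size of $(A,b,\bar Q,\bar r)$, $1/\sigma$ and $\log(1/\epsilon)$. Then every problem in $\mathsf{UEOPL}$ can be solved in randomized polynomial time.
\end{corollary}
\begin{proof}
The algorithm reads polynomially many bits of the perturbed data, and these can be sampled with exponentially small statistical error. Run it on the program of Theorem~\ref{th:qp}, check the decoded answer, and repeat if necessary.
\end{proof}

\noindent{\bf Remark.} Thus, under the hardness assumptions above, no method with polynomial-time iterations has both a polynomial burn-in and an inverse polynomial linear rate on all perturbed programs. In Theorem~\ref{th:qp} the constraints are not perturbed, and their Hoffman constant may be exponential. We prove nothing for quadratic programs with perturbed or well-conditioned constraints, and we do not obtain hardness for all of $\mathsf{CLS}$. Theorem~\ref{th:oracle} assumes no bound on third derivatives, as in \cite{ZL}.

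\section{Key Lemmas}
Both theorems pass through the following intermediate problem.
\begin{definition}
Let $w\in(0,1]^N$ be weights and let $\Lambda\ge1$. A function $G$ is $\Lambda$-scaled if it is a sum of $C^2$ terms $G_\alpha$ for which there are numbers $\lambda_\alpha$ with
$$\|\nabla G_\alpha\|,\ \|\nabla^2G_\alpha\|\le\lambda_\alpha\ \mbox{ on }[-8,8]^N,\qquad \sum_{\alpha\ni i}\lambda_\alpha\le\Lambda w_i\ \mbox{ for all }i.$$
Here $\alpha\ni i$ means that $G_\alpha$ depends on $z_i$. A point $z\in[0,1]^N$ is $\delta$-stationary if, for all $i$,
$$z_i>0\ \Rightarrow\ \partial_iG(z)\le\delta w_i,\qquad z_i<1\ \Rightarrow\ \partial_iG(z)\ge-\delta w_i .$$
\end{definition}
Summing over the terms shows that a $\Lambda$-scaled function satisfies, on $[-8,8]^N$,
\begin{equation}\label{scaled}
|\partial_iG|\le\Lambda w_i,\qquad \|\nabla\partial_iG\|\le\Lambda w_i,\qquad |v^T\nabla^2G\,v|\le\Lambda\sum_iw_iv_i^2 .
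\end{equation}
In our applications $N$, $\Lambda$ and $1/\delta$ are polynomial, while the weights become exponentially small.

\subsection{Three Lemmas on a Counter}\label{sub:counter}
Fix a line with $T=K^J$, and write labels with $J$ digits in base $K$. The counter has levels $j=1,\dots,J'$, where $J'>J$. A level $j\le J$ has \emph{registers} $(j,0),\dots,(j,K-1)$, and a level $j>J$ has the single register $(j,0)$. We write $\ell_j$ for the last register of level $j$. Register $\ell$ consists of a \emph{content} $q_\ell\in\R^m$ and a \emph{switch} $s_\ell\in\R$. It is \emph{on} if $s_\ell>1/2$ and \emph{off} otherwise.

The switches define a number $a=(a_1,\dots,a_J)$ with digits
$$a_j=\min\big(\{k:(j,k)\mbox{ is off}\}\cup\{K-1\}\big).$$
The \emph{label of register} $(j,k)$ is $(a_1,\dots,a_{j-1},k,K-1,\dots,K-1)$ if $j\le J$, and $a$ if $j>J$. Each register $\ell=(j,k)$ has a \emph{test function} $V_\ell$, which depends on $q_\ell$ and on the switches of levels $1,\dots,j-1$.

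\begin{assumption}\label{as:test}
There are $\eta\in(0,1/4]$ and $B\ge1$ such that the following hold on $[0,1]^N$.
\begin{enumerate}
\item[\rm(a)] The derivative of $V_\ell$ in any switch is at most $B$ in absolute value.
\end{enumerate}
Moreover, whenever the switches of levels $1,\dots,j-1$ lie in $[0,\eta]\cup\{1\}$:
\begin{enumerate}
\item[\rm(b)] if $q_\ell$ is a key with the label of $\ell$, then $V_\ell\le-1$;
\item[\rm(c)] if $V_\ell\le1$, then the rounding $u$ of $q_\ell$ is a key with the label of $\ell$, and $(1-2u_i)\,\partial V_\ell/\partial q_{\ell i}\ge\eta$ for all $i$.
\end{enumerate}
\end{assumption}

Let $\rho$ and $\kappa$ be the largest powers of $1/4$ satisfying
\begin{equation}\label{param}
\rho\le\frac1{8KB},\qquad \kappa\le\frac{\rho\eta^2}{8Km},\qquad\mbox{and set }\ \delta=\frac\kappa4 .
\end{equation}
The variables of level $j$ get weight $\rho^j$.

The last component is a \emph{reader}. It has its own weighted variables, including an output $o\in\R^m$, and a function $E$ of these variables and of the registers of levels $1,\dots,J$. We require that
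\begin{equation}\label{reader}
|\partial_iE|\le\kappa\rho^J/4\ \mbox{ on $[0,1]^N$, for every register variable $z_i$.}
\end{equation}
For $a>0$ let $\ell(a)=(j,a_j-1)$, where $a_j$ is the last nonzero digit of $a$. This register is on and has label $a-1$. The reader is \emph{correct} at a point if $o=u^0$ in case $a=0$, and $o=S(q_{\ell(a)})$ in case $a>0$.

Let $z\in\R^N$ collect all variables. Put $(s_j^+,q_j^+)=(s_{\ell_{j+1}},q_{\ell_{j+1}})$ for $j<J'$ and $(s_{J'}^+,q_{J'}^+)=(1,o)$, and define
\begin{equation}\label{G}
G(z)=\sum_{\ell=(j,k)}\rho^j\Big(s_\ell V_\ell+\kappa\,s_j^+D(q_\ell,q_j^+)\Big)+E .
\end{equation}
The first term locks a register onto a key. The second lets a key pass from one level to the slightly heavier level before it. In the next three lemmas, $z$ is a $\delta$-stationary point of $G$.

We first record two derivatives for a register $\ell=(j,k)$:
\begin{align}
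\rho^{-j}\,\partial G/\partial s_\ell&=V_\ell+r_1, &&|r_1|\le\tfrac12,\label{ds}\\
\rho^{-j}\,\partial G/\partial q_{\ell i}&=s_\ell\,(\partial V_\ell/\partial q_{\ell i}+r_2)+\kappa s_j^+(1-2q^+_{ji})+r_3,&&|r_2|\le\tfrac\eta2,\ |r_3|\le\tfrac\kappa4.\label{dq}
\end{align}
Indeed, the tests of later levels contribute at most $KB\rho/(1-\rho)\le1/4$ to $r_1$. If $\ell=\ell_j$, the coupling to level $j-1$ contributes at most $\kappa Km/\rho\le1/8$ to $r_1$ and at most $\kappa K/\rho\le\eta/2$ to $r_2$. The function $E$ contributes at most $\kappa/4$ to each of $r_1$ and $r_3$.

\begin{lemma}[Locking]\label{lock}
For every register $\ell$:
\begin{enumerate}
\item[\rm(a)] if $s_\ell>0$, then the conclusion of Assumption~\ref{as:test}{\rm(c)} holds;
\item[\rm(b)] if $q_\ell$ is a key with the label of $\ell$, then $s_\ell=1$;
\item[\rm(c)] if $s_\ell>\eta$, then $s_\ell=1$ and $q_\ell$ is a key with the label of $\ell$.
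\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on the level $j$. By part (c) for the earlier levels, Assumption~\ref{as:test}(b),(c) apply to $\ell$. If $s_\ell>0$, then \eqref{ds} gives $V_\ell\le\delta+1/2\le1$, which proves (a). In case (b), the right side of \eqref{ds} is at most $-1/2<-\delta$, so $s_\ell=1$. In case (c), let $u$ be the rounding of $q_\ell$. By (a) and \eqref{dq},
$$(1-2u_i)\rho^{-j}\,\partial G/\partial q_{\ell i}\ge\eta^2/2-5\kappa/4>\delta .$$
Hence $q_\ell=u$, and (b) applies.
\end{proof}

\begin{lemma}[Copying]\label{copy}
Let $\ell$ be a register of level $j$. Suppose $s_j^+=1$ and $u=q_j^+$ is a key with the label of $\ell$. Then either $\ell$ is on, or $u$ and the rounding of $q_\ell$ form a solution of type {\rm(iii)}.
\end{lemma}
\begin{proof}
Suppose the second alternative fails. By Lemma~\ref{lock}(a), either $s_\ell=0$ or $q_\ell$ rounds to $u$. In both cases the first term of \eqref{dq}, multiplied by $1-2u_i$, is nonnegative. Therefore
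$$(1-2u_i)\rho^{-j}\,\partial G/\partial q_{\ell i}\ge3\kappa/4>\delta.$$
So $q_\ell=u$, and $\ell$ is on by Lemma~\ref{lock}(b).
\end{proof}

\begin{lemma}[Carrying]\label{carry}
If the reader is correct at $z$, then a solution of the line occurs among $o$ and the roundings of the contents.
\end{lemma}
\begin{proof}
Suppose there is no solution of type (ii) or (iii) among these strings. If $a>0$, then $q_{\ell(a)}$ is a key with label $a-1$ by Lemma~\ref{lock}(c). Hence, for any $a$, the output $o$ is a key with label $a$. Lemmas~\ref{copy} and \ref{lock}(c) show in turn that $\ell_{J'},\dots,\ell_{J+1}$ are on and hold keys with label $a$.

Now suppose $j\le J$ and $\ell_{j+1}$ is on. Its label is $(a_1,\dots,a_j,K-1,\dots,K-1)$, which is also the label of $(j,a_j)$. So $(j,a_j)$ is on by Lemma~\ref{copy}. By the definition of $a_j$ this forces $a_j=K-1$, and thus $\ell_j$ is on. By induction $\ell_1$ is on, and it holds a key with label $T-1$.
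\end{proof}

\subsection{Averaging Out the Perturbation}\label{sub:avg}
We use a smooth wave for Theorem~\ref{th:oracle} and a triangular wave for Theorem~\ref{th:qp}. Each comes with a family of periodic functions $\psi_e$, $|e|\le1/4$:
\begin{align}
\omega(t)&=\tfrac12(1-\cos\pi t),&\psi_e&=\tfrac8{\pi^2}\,e\,\omega;\label{cos}\\
\omega(t)&=\dist(t,2\mathbb{Z}),&\psi_e&=\tfrac12\omega(1-\omega)+e\,\omega.\label{tent}
\end{align}
Let $Y_e(c)=\argmin_t\{(t-c)^2+\psi_e(t)\}$. The next lemma is proved in Appendix~\ref{app:wave}.
\begin{lemma}\label{wave}
In both cases, $\omega$ is $2$-Lipschitz with values in $[0,1]$, $\psi_e$ is $1$-Lipschitz, $\psi_e-\psi_{e'}$ is $2|e-e'|$-Lipschitz, and $t^2/2+\psi_e(t)$ is convex. The function $\omega\circ Y_e$ is $4$-Lipschitz and $2$-periodic, and its mean over a period is $(1-e)/2$.
\end{lemma}

Let $G$ be $\Lambda$-scaled, with weights that are powers of $1/4$, and let $0<\delta\le1$. Set
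$$\mu=\frac{\delta}{320N\Lambda^2},\qquad\tau=\mu\delta .$$
We represent $z_i$ by $R$ coordinates $y_{i1},\dots,y_{iR}$, so that $y$ has $n_0=NR$ coordinates. Let $d_0$ be the largest power of two with $d_0\le n_0^{-4}$, and put
$$d_i=d_0\sqrt{w_i},\qquad d_{\min}=\min_id_i,\qquad \epsilon_1=\frac{\tau d_{\min}}{n_0},\qquad Z_i(y)=\frac1R\sum_{\nu=1}^R\omega(y_{i\nu}/d_i).$$
We take $R$ larger than a suitable absolute constant and such that
\begin{equation}\label{R}
R\ge(72/\tau)^2,\qquad 2N(2/\epsilon_1)^{N+2}\exp(-\tau^2R/8)\le1/20 .
\end{equation}
Since $\log(1/\epsilon_1)$ grows only logarithmically in $R$, a value polynomial in $N$, $1/\tau$ and $\log(1/\min_iw_i)$ suffices.

For a symmetric matrix $\Xi$ with $\|\Xi\|\le n_0^{-1/2}$, a center $c\in\R^{n_0}$ and $e\in[-\frac14,\frac14]^N$, define
\begin{equation}\label{H}
H(y;\Xi,c,e)=(y-c)^T(I+\Xi)(y-c)+\sum_{i,\nu}d_i^2\,\psi_{e_i}(y_{i\nu}/d_i).
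\end{equation}
By Lemma~\ref{wave}, $H$ is strongly convex with modulus $1/2$. Let $y(\Xi,c,e)$ be its minimizer on $\R^{n_0}$. By \eqref{stab} it lies within $4d_0\sqrt{n_0}<1/4$ of $c$. It therefore lies in $[0,1]^{n_0}$ whenever
\begin{equation}\label{inside}
\|c-\one/2\|_\infty\le1/4 .
\end{equation}

\begin{lemma}[Averaging]\label{avg}
Fix $\Xi$ and $e$, and let $c$ be Gaussian with covariance at least $n_0^{-6}I$. With probability at least $1-2N\exp(-\tau^2R/8)$,
\begin{equation}\label{good}
\Big|Z_i\big(y(\Xi,c,e)\big)-\frac{1-e_i}2\Big|\le\frac\tau2\quad\mbox{for all }i .
\end{equation}
\end{lemma}
\begin{proof}
Fix $i$ and write $y=y(\Xi,c,e)$. Delete from \eqref{H} the periodic terms of all groups $i'$ with $d_{i'}\le d_i$, and let $y'$ minimize what remains. By \eqref{stab}, $\|y-y'\|\le4d_i\sqrt{n_0}$. After a shift of the variable by $c$, the remaining function involves $c$ only through the groups with $d_{i'}>d_i$. Hence $y'-c$ does not depend on $c_{i1},\dots,c_{iR}$.

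The optimality conditions in coordinate $(i,\nu)$ are
$$y'_{i\nu}=c_{i\nu}-(\Xi(y'-c))_{i\nu},\qquad \frac{y_{i\nu}}{d_i}=Y_{e_i}\Big(\frac{c_{i\nu}-(\Xi(y-c))_{i\nu}}{d_i}\Big).$$
Lemma~\ref{wave} and the Cauchy--Schwarz inequality then give
$$\Big|Z_i(y)-\frac1R\sum_\nu\omega\big(Y_{e_i}(y'_{i\nu}/d_i)\big)\Big|\le\frac{4\|\Xi(y-y')\|}{d_i\sqrt R}\le\frac{16}{\sqrt R}.$$

Write $c=c'+n_0^{-3}g'$, where $g'$ is standard Gaussian and independent of $c'$. Condition on $c'$ and on the entries of $g'$ outside group $i$. Then $y'_{i1},\dots,y'_{iR}$ are independent Gaussians with standard deviation $n_0^{-3}$, and their densities have total variation at most $n_0^3$. The function $t\mapsto\omega(Y_{e_i}(t/d_i))-(1-e_i)/2$ has an antiderivative bounded by $2d_i$. Integration by parts shows that each term of the last sum has expectation within $2d_in_0^3\le2/n_0$ of $(1-e_i)/2$. Since $16/\sqrt R+2/n_0\le\tau/4$, Hoeffding's inequality with deviation $\tau/4$ and a union bound over $i$ finish the proof.
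\end{proof}

Thus $Z_i$ responds linearly to the force $e_i$, however large the noise is compared with $d_i$. We now cancel this response by a concave term, so that only $G$ is left. Let $U=[\frac12,\frac9{16}]$, and let $\Pi$ be the projection onto $U$. For $Z\in[0,1]^N$ write $z=16Z-8\cdot\one$, and define
\begin{align}
F(Z)&=\sum_id_i^2\big(Z_i(1-Z_i)+\dist(Z_i,U)^2\big)+\mu d_0^2\,G(z),\label{F}\\
e_i(Z)&=\partial_iF(Z)/d_i^2=1-2\Pi Z_i+16\mu\,\partial_iG(z)/w_i .\label{e}
\end{align}
By \eqref{scaled}, $|e_i(Z)|\le3/16$ and $e_i(\cdot)$ is $3$-Lipschitz. Let $\hat z(y)$ be the projection of $16Z(y)-8\cdot\one$ onto $[0,1]^N$.

\begin{lemma}[Decoding]\label{decode}
Suppose $(\Xi,c,e)$ satisfies \eqref{good}. If $\|y-y(\Xi,c,e)\|\le\tau d_{\min}/4$ and $|e_i-e_i(Z(y))|\le\tau$ for all $i$, then $\hat z(y)$ is a $\delta$-stationary point of $G$.
\end{lemma}
\begin{proof}
Write $Z=Z(y)$ and $\hat z=\hat z(y)$. Since $Z_i(\cdot)$ is $(2/d_i)$-Lipschitz, $|Z_i-(1-e_i(Z))/2|\le2\tau$. Multiplying by $16$ and using \eqref{e}, we get
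\begin{equation}\label{normal}
\big|z_i-\hat z_i+128\mu\,\partial_iG(z)/w_i\big|\le32\mu\delta .
\end{equation}
In particular $|z_i-\hat z_i|\le160\mu\Lambda$ for all $i$. So \eqref{scaled} gives $|\partial_iG(\hat z)-\partial_iG(z)|\le\delta w_i/2$. If $\hat z_i>0$, then $z_i\ge\hat z_i$, and \eqref{normal} gives $\partial_iG(z)\le\delta w_i/4$. Hence $\partial_iG(\hat z)\le\delta w_i$. The case $\hat z_i<1$ is symmetric.
\end{proof}

\section{Iteration Complexity: Proof of Theorem~\ref{th:oracle}}
Fix a power of two $K$, which will depend only on $\gamma$. In this section ``polynomial'' means polynomial in $J$ for this $K$, and $J$ is large.

\subsection{The counter for a random line}
Let $T=K^J$ and $m=3\log_2T$. For each label $t$ there is one key $u^t$, whose last $2\log_2T$ bits are independent and uniform. Let $S(u^t)=u^{t+1}$ for $t<T-1$. The only solution is $u^{T-1}$.

Fix two smooth nondecreasing functions. The first, $\chi$, equals $0$ on $(-\infty,\frac14]$ and $1$ on $[\frac34,\infty)$, and has $\chi'\le4$. The second, $\vartheta$, equals $32t-3$ for $t\le\frac5{32}$ and $3$ for $t\ge\frac14$. With $\eta=1/(4\sqrt m)$, put
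$$\Theta(q;u)=\vartheta\big(\|q-u-\eta(2u-\one)\|^2\big)\in[-3,3].$$
Then $\Theta(u;u)=-1$, and $\Theta(\cdot\,;u)\equiv3$ near every point that does not round to $u$. If $q\in[0,1]^m$ and $\Theta(q;u)\le1$, then $(1-2u_i)\partial_i\Theta=64(|q_i-u_i|+\eta)\ge\eta$.

Let $\mathbb{E}_s$ be the average over on/off patterns in which each register $\ell$ is independently on with probability $\chi(s_\ell)$. A pattern determines $a$ and the label $t(\ell)$ of each register. Define
\begin{gather*}
V_\ell=\mathbb{E}_s\,\Theta(q_\ell;u^{t(\ell)}),\qquad E=\kappa\rho^{J'-1}D(o,\mathbb{E}_sO_a),\\
O_0=u^0,\qquad O_a=\tfrac14\big(3-\Theta(q_{\ell(a)};u^{a-1})\big)\,u^a\quad(a>0).
\end{gather*}
The only variables of the reader are those of $o$, with weight $\kappa\rho^{J'-1}$.

Switches in $[0,\eta]\cup\{1\}$ determine their part of the pattern, so Assumption~\ref{as:test} holds with $B=24$. Hence $\rho\ge1/(768K)$. The partial derivatives of the entries of $\mathbb{E}_sO_a$ are bounded by an absolute constant $C_0\ge1$. So \eqref{reader} holds for the least $J'$ with $\rho^{J'-1-J}\le1/(4C_0m)$.

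At a $\delta$-stationary point, Lemma~\ref{lock}(c) gives $\mathbb{E}_sO_a=u^a$. Then $(1-2u^a_i)\,\partial G/\partial o_i$ is at least $1-\rho>\delta$ times the weight of $o_i$. Thus $o=u^a$, and the reader is correct.

Each term of \eqref{G} has first and second derivatives bounded by a polynomial times the least weight of its variables. So $G$ is $\Lambda$-scaled, where $N$, $\Lambda$ and $1/\delta$ are polynomial and do not depend on the keys.

\subsection{The hard function}
Apply Section~\ref{sub:avg} with the wave \eqref{cos}. Let $n=n_0$ and
$$\bar f(y)=\|y-\one/2\|^2+\tfrac8{\pi^2}R\,F(Z(y)).$$
With $c=\one/2-g/(2n)$, the chain rule gives
\begin{equation}\label{grad}
\nabla f(y)=\nabla_yH(y;0,c,e)\quad\mbox{at }e=e(Z(y)).
\end{equation}
The same computation bounds the partial derivatives of $\bar f$ by $2$ on the box. Along a unit direction, the derivative $\dot Z$ satisfies $R\sum_id_i^2\dot Z_i^2\le\pi^2/4$. Moreover $|\psi_e''|\le1$, and the curvature of $F$ along $\dot Z$ is at most $3\sum_id_i^2\dot Z_i^2$ in absolute value. So $\nabla\bar f$ is Lipschitz with constant $2+1+6=9$.

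Take a grid in $[-\frac14,\frac14]^N$ with mesh at most $\epsilon_1$ and at most $(2/\epsilon_1)^N$ points. By Lemma~\ref{avg} and \eqref{R}, except with probability $1/20+o(1)$ over $g$, \eqref{inside} holds and \eqref{good} holds for $\Xi=0$ and every grid point $e$.

On this event, let $y$ be an $\epsilon_1$-solution, and let $e$ be a grid point nearest to $e(Z(y))$. By \eqref{grad} and Lemma~\ref{wave}, $y$ minimizes over the box the sum of $H(\cdot\,;0,c,e)$ and a $3\epsilon_1$-Lipschitz function. So $\|y-y(0,c,e)\|\le12\epsilon_1\le\tau d_{\min}/4$. By Lemmas~\ref{decode} and \ref{carry}, one of at most $J'K+1$ strings read from $\hat z(y)$ is $u^{T-1}$.

\subsection{Counting the evaluations}
Give the algorithm $u^0$. A \emph{probe} names a string, learns whether it is a key, and if so receives the next key, if there is one. The map $Z$ does not depend on the keys. Near any point $z$, the function $G$ depends only on $u^0$, on those rounded contents that are keys, and on their successors. So $J'K$ probes simulate one evaluation of $(f,\nabla f)$. We also count the strings read from the final answer as probes.

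Compare the true answers with those of an oracle that rejects every string not yet handed to the algorithm. Under that oracle, the keys not yet handed over are independent of the transcript, so a given probe names one of them with probability at most $T^{-2}$. Until this happens the two runs coincide, and each probe hands over at most the next key. Hence an algorithm with fewer than $T$ probes names $u^{T-1}$ with probability at most $1/T$.

Consequently, with fewer than $K^J/(J'K+1)-1$ evaluations, an $\epsilon_1$-solution is found with probability at most $1/10$. There is a constant $C_1$ with $\epsilon_1\ge\rho^{J/2}J^{-C_1}$. Given $\epsilon$, take the largest $J$ for which $\rho^{J/2}J^{-C_1}\ge\epsilon$. Then
$$J=(2+o(1))\frac{\log(1/\epsilon)}{\log(1/\rho)}.$$
So $n$ is polylogarithmic in $1/\epsilon$, and the number of evaluations needed is at least
$$(1/\epsilon)^{2\log K/\log(768K)-o(1)}.$$
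For large $K$ the exponent exceeds $2-\gamma$. \qed

\section{Quadratic Programming: Proof of Theorem~\ref{th:qp}}
In this section ``polynomial'' refers to the size of the instance of {\sc Line}, which we may assume to be large. The constants in $\mathcal{O}(\cdot)$ are absolute.

\subsection{The counter as a polynomial of degree seven}
Take $K=2$, so that $a_j$ is the rounding of $s_{(j,0)}$. The statement ``$q_\ell$ is a key with the label of $\ell$'' is then a conjunction of clauses in $q_\ell$ and the earlier switches, each with at most three distinct variables. Let $M$ bound the number of these clauses. For a clause $C$, let $\pi_C$ be the product of one minus its literals. With $\Gamma=200M$, set
$$V_\ell=-2+\Gamma\Big(\sum_iq_{\ell i}(1-q_{\ell i})+\sum_C\pi_C^2\Big),\qquad\eta=1/\Gamma,\qquad B=2\Gamma M .$$

We check Assumption~\ref{as:test}. Part (a) is clear. In (b), every $\pi_C$ is at most $\eta$, so $V_\ell\le-2+M/\Gamma\le-1$. In (c), the bracket is at most $3/\Gamma$, so $|q_{\ell i}-u_i|\le6/\Gamma$. A clause violated after rounding would have $\pi_C^2\ge1/64>3/\Gamma$. So all clauses are satisfied, and therefore $\pi_C\le6/\Gamma$. This gives
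$$(1-2u_i)\,\partial V_\ell/\partial q_{\ell i}\ge\Gamma-12-12M\ge\eta .$$

The reader is a circuit with gates $p=1,\dots,M'$ in topological order, each the conjunction of two literals. The first gates compute $s_\ell\wedge s_\ell$ and $s_\ell\wedge q_{\ell i}$ for the registers of levels at most $J$. The others read only earlier gates. They compute $u^0$ if $a=0$ and $S(q_{\ell(a)})$ otherwise, in $m$ distinct gates that form $o$. Gate $p$ has a variable $z_p$ with weight $w_p=\kappa\rho^{J+p}$. Its input literals $l_p,l_p'$ have the form $z_i$ or $1-z_i$. Put
$$E=\sum_pw_pz_p\big(\tfrac32-l_p-l_p'\big),\qquad J'=J+M'+1 .$$
Then \eqref{reader} holds because $2\sum_pw_p\le4\kappa\rho^{J+1}$. Also
$$\big|\partial_pG/w_p-(\tfrac32-l_p-l_p')\big|\le4\rho\le1/16 .$$
Consider a $\delta$-stationary point. By Lemma~\ref{lock}(c) and induction on $p$, we have $l_p+l_p'=2$ if gate $p$ should be true, and $l_p+l_p'\le5/4$ if it should be false. Since $\delta<1/8$, the variable $z_p$ takes exactly the right Boolean value. So the reader is correct, and by Lemma~\ref{carry} every $\delta$-stationary point yields a solution.

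The function $G$ has polynomially many monomials, each of degree at most $7$. Each coefficient is at most a polynomial times the least weight of the variables in its monomial. So $G$ is $\Lambda$-scaled with polynomial $\Lambda$, the terms $G_\alpha$ being the monomials. We apply Section~\ref{sub:avg} to it with the wave \eqref{tent}.

\subsection{The polytope}
Call a convex function \emph{representable} if we can compute in polynomial time a system of linear inequalities, with bounded auxiliary variables, whose projection is its epigraph. This property is preserved by nonnegative sums and affine substitutions. The next two lemmas are proved in Appendices~\ref{app:saw} and \ref{app:Phi}.

\begin{lemma}\label{saw}
Let $d=2^{-p}$ with $p\ge1$, and let $I_d(y)=y^2+d^2\omega(y/d)(1-\omega(y/d))$ be the piecewise linear interpolant of $y^2$ on $d\mathbb{Z}$. There is a polytope $C_d\subseteq[0,1]\times\R\times[0,1]$, given as a projection of $\mathcal{O}(p)$ linear inequalities, which contains $(y,I_d(y),\omega(y/d))$ for all $y\in[0,1]$ and satisfies
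$$h\ge I_d(y)+d^2|\zeta-\omega(y/d)|\quad\mbox{for all }(y,h,\zeta)\in C_d .$$
\end{lemma}

\begin{lemma}\label{Phi}
There is a representable function $\Phi$, finite near $[0,1]^{n_0}$ and with $\Phi(0)=0$, with the following property. Let $\zeta\in[0,1]^{n_0}$, $Z_i=\frac1R\sum_\nu\zeta_{i\nu}$ and $\lambda\in\partial\Phi(\zeta)$. Then there is $e\in[-\frac14,\frac14]^N$ such that, for all $i$ and $\nu$,
\begin{equation}\label{lambda}
|e_i-e_i(Z)|\le\tau/2,\qquad\big|\lambda_{i\nu}/d_i^2-(4\zeta_{i\nu}-2+e_i)\big|\le4\epsilon_1 .
\end{equation}
\end{lemma}

Define the representable function
\begin{equation}\label{phi}
\varphi(y)=\min\Big\{\tfrac52\sum_{i,\nu}h_{i\nu}+\Phi(\zeta)\ :\ (y_{i\nu},h_{i\nu},\zeta_{i\nu})\in C_{d_i}\mbox{ for all }i,\nu\Big\},\qquad y\in[0,1]^{n_0}.
\end{equation}
By \eqref{lambda}, $|\lambda_{i\nu}|\le\frac52d_i^2$. So Lemma~\ref{saw} shows that the minimum is attained at $h_{i\nu}=I_{d_i}(y_{i\nu})$ and $\zeta_{i\nu}=\omega(y_{i\nu}/d_i)$. In particular $|\varphi|\le5n_0$. The unperturbed program is
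\begin{equation}\label{QP}
\begin{array}{ll}
\mbox{minimize}&\displaystyle t-\frac{\frac32\|y\|^2+\one^Ty}{10n_0}\\[8pt]
\mbox{subject to}&\varphi(y)\le10n_0\,(t-\frac12),\quad y\in[0,1]^{n_0},\ t\in[0,1].
\end{array}
\end{equation}

To put it in the form \eqref{P}, write out the linear system for $\varphi$, shift its auxiliary variables to be nonnegative, and add slacks. Let $\xi$ collect these variables, and let $n$ be the dimension of $x=(y,t,\xi)$. Finally rescale $\xi$ so that $0\le\xi_i\le\epsilon_0$ on the feasible set, where $\epsilon_0=\epsilon_1^2/(60n^3)$. All data have polynomial size. This rescaling shields only the convex function $\varphi$ from the noise. The nonconvexity is carried by $y$, which has unit size and is fully perturbed.

\subsection{Stationary points of the perturbed program}
Let $\sigma=n_0^{-4}$ and $\sigma_1=10n_0\sigma$, and let $f$ be given by \eqref{model}. Subscripts on $W$ and $g$ denote blocks.

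\medskip\noindent{\bf Step 1. The good event.} For $|\alpha-1|\le1/n_0$ and $t\in[0,1]$, define
\begin{equation}\label{Xi}
\Xi=\tfrac32\Big(1-\frac1\alpha\Big)I+\frac{\sigma_1W_{yy}}{2\alpha},\qquad
\beta=\frac{\one-\sigma_1g_y-\sigma_1tW_{yt}}\alpha,\qquad c=\tfrac12(I+\Xi)^{-1}\beta .
\end{equation}
Except with probability $1/20$, all entries of $W$ and $g$ are at most $n_0$ in absolute value. The bound on $W$ gives $\|\Xi\|=\mathcal{O}(1/n_0)$. The two bounds together give $\|c-\one/2\|=\mathcal{O}(n_0^{-1/2})$, and hence \eqref{inside}. For fixed $\alpha$, $t$ and such a $W$, the vector $c$ is Gaussian with covariance
$$(\sigma_1/2\alpha)^2(I+\Xi)^{-2}\succeq n_0^{-6}I.$$
Take a grid for $(\alpha,t,e)$ with mesh at most $\epsilon_1$ and at most $(2/\epsilon_1)^{N+2}$ points. By Lemma~\ref{avg} and \eqref{R}, with probability at least $9/10$ the entries are bounded as above and \eqref{good} holds at every grid point. We work on this event. On it, the partial derivatives of $f$ are bounded by $2n$ on $P$, and $\|\nabla^2f\|\le2n$.

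\medskip\noindent{\bf Step 2. A variational inequality.} We use Hoffman's bound \cite[Section~10.4]{Sch}. There is $\theta\ge1$, computable and of polynomial bit size, such that every $x\in P$ is within $\theta\|Ax-b'\|$ of $\{x'\in P:Ax'=b'\}$ whenever this set is nonempty.

Let $x$ be an $\epsilon$-solution. There is a feasible $\hat x=(\hat y,\hat t,\hat\xi)$ within $\theta\epsilon$ of $x$. Every feasible $x'$ is within $\theta\epsilon$ of some $x''\in P$ with $Ax''=Ax$, and such a point satisfies $\nabla f(x)^T(x''-x)\ge-\epsilon\sqrt n$. So for $\epsilon=\epsilon_0/(10\theta n^2)$ we obtain
\begin{equation}\label{VI}
\|x-\hat x\|\le\epsilon_0,\qquad\nabla f(\hat x)^T(x'-\hat x)\ge-\epsilon_0\quad\mbox{for all feasible }x'.
\end{equation}

Let $\alpha=\partial_tf(\hat x)=1+\mathcal{O}(n_0^{-2})$ and $v=(10n_0/\alpha)\nabla_yf(\hat x)$. Given $y'$, choose in \eqref{VI} a feasible point with $t'=\frac12+\varphi(y')/(10n_0)$. The variables $\xi$ contribute at most $2n^2\epsilon_0$, and $\hat t\ge\frac12+\varphi(\hat y)/(10n_0)$. Hence
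$$\varphi(y')+v^Ty'\ge\varphi(\hat y)+v^T\hat y-\epsilon_1^2\quad\mbox{for all }y'\in[0,1]^{n_0}.$$
Let $y^*$ minimize $\varphi(y')+v^Ty'+\|y'-\hat y\|^2$ over the box. Then $\|y^*-\hat y\|\le\epsilon_1$. Also $y^*$ minimizes $\varphi(y')+(v^*)^Ty'$ over the box, where $v^*=v+2(y^*-\hat y)$. Writing out $\nabla_yf(\hat x)$, and using \eqref{Xi} at $(\alpha,\hat t)$, we find
\begin{equation}\label{vstar}
\|3y^*+v^*-(2\Xi y^*-\beta)\|=\mathcal{O}(\epsilon_1).
\end{equation}

\medskip\noindent{\bf Step 3. Separating the coordinates.} Put $\zeta^*_{i\nu}=\omega(y^*_{i\nu}/d_i)$ and $h^*_{i\nu}=I_{d_i}(y^*_{i\nu})$. By \eqref{phi}, $(y^*,h^*,\zeta^*)$ minimizes the convex function $\frac52\sum h_{i\nu}+\Phi(\zeta)+(v^*)^Ty$ over the product of the polytopes $C_{d_i}$. It remains a minimizer when $\Phi(\zeta)$ is replaced by $\lambda^T\zeta$ for a suitable $\lambda\in\partial\Phi(\zeta^*)$. Let $e$ be given by Lemma~\ref{Phi}.

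Fix a coordinate and drop its indices. Then $y^*$ minimizes
$$k_1(y)=\tfrac52I_d(y)+\lambda\,\omega(y/d)+v^*y$$
on $[0,1]$. Compare it with the convex function $k_2(y)=y^2+d^2\psi_e(y/d)+(3y^*+v^*)y$. Writing $\omega$ for $\omega(y/d)$, we have
$$k_1(y)-k_2(y)=\big[\tfrac32y^2-3y^*y\big]+\big[2d^2\omega(1-\omega)+(\lambda-d^2e)\,\omega\big].$$
The first bracket has zero derivative at $y^*$. By \eqref{lambda}, the derivative of the second with respect to $\omega$ at $\zeta^*$ is at most $4d^2\epsilon_1$ in absolute value. So the derivatives of $k_2$ at $y^*$ in feasible unit directions are at least $-4\epsilon_1$. Hence the restriction of $k_2$ to $[0,1]$ has a subgradient at $y^*$ of size at most $4\epsilon_1$.

Now collect all coordinates. Up to a constant,
$$H(y;\Xi,c,e)=\|y\|^2+\sum_{i,\nu}d_i^2\psi_{e_i}(y_{i\nu}/d_i)+y^T\Xi y-\beta^Ty .$$
So by \eqref{vstar}, the restriction of $H$ to the box has a subgradient of norm $\mathcal{O}(\sqrt{n_0}\,\epsilon_1)$ at $y^*$.

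\medskip\noindent{\bf Step 4. Decoding.} Move $(\alpha,\hat t,e)$ to a nearest grid point, with data $(\Xi',c',e')$. This changes $H$ by a function that is $\mathcal{O}(\sqrt{n_0}\,\epsilon_1)$-Lipschitz on the box. Let $y$ be the first block of $x$, so that $\|y-y^*\|\le2\epsilon_1$. By \eqref{stab} and \eqref{inside},
$$\|y-y(\Xi',c',e')\|=\mathcal{O}(\sqrt{n_0}\,\epsilon_1)\le\tau d_{\min}/4 .$$
Also $\|Z(y)-Z(y^*)\|\le4\epsilon_1/d_{\min}=4\tau/n_0$, and therefore
$$|e_i'-e_i(Z(y))|\le\epsilon_1+\tau/2+12\tau/n_0\le\tau .$$
By Lemma~\ref{decode}, $\hat z(y)$ is a $\delta$-stationary point of $G$. It is computable from $x$ in polynomial time, and Lemma~\ref{carry} gives a solution of the instance. \qed

\appendix
\section{Proof of Lemma~\ref{wave}}\label{app:wave}
The Lipschitz bounds on $\omega$ and $\psi_e$ follow by differentiation. In case \eqref{cos}, $\psi_e''(t)=4e\cos\pi t\ge-1$. In case \eqref{tent}, $\psi_e''=-1$ between integers, and $\psi_e'$ jumps by $1\pm2e>0$ at the integers. So $t^2/2+\psi_e$ is convex. Since $2c$ is a subgradient at $Y_e(c)$ of the $1$-strongly convex function $t^2+\psi_e$, the map $Y_e$ is $2$-Lipschitz. Clearly $Y_e(c+2)=Y_e(c)+2$.

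In case \eqref{cos}, substitute $c=t+\psi_e'(t)/2$. The mean of $\omega\circ Y_e$ is then
$$\frac12\int_0^2\frac{1-\cos\pi t}2\,(1+2e\cos\pi t)\,dt=\frac{1-e}2 .$$
In case \eqref{tent}, $\omega\circ Y_e$ is even, so it suffices to consider $c\in[0,1]$. Replacing $t$ by $\omega(t)$ leaves $\psi_e$ unchanged and does not increase $|t-c|$. Hence $Y_e(c)\in[0,1]$, and it equals the projection of $2c-\frac12-e$ onto $[0,1]$. The integral of this projection over $c\in[0,1]$ is $(1-e)/2$. \qed

\section{Proof of Lemma~\ref{saw}}\label{app:saw}
Let $\Delta(x)=2\min\{x,1-x\}$. Its $p$-th iterate on $[0,1]$ is $\Delta^p(y)=\omega(y/d)$. Let $C_d$ consist of the points $(y,h,\zeta)$ with
$$y=x_0\in[0,1],\qquad 0\le x_l\le\Delta(x_{l-1})\ \ (1\le l\le p),\qquad h=y-\sum_{l=1}^p4^{-l}x_l,\qquad\zeta=x_p .$$
Iterating the identity $x(1-x)=\frac14\Delta(x)+\frac14\Delta(x)(1-\Delta(x))$ shows that the choice $x_l=\Delta^l(y)$ gives $h=I_d(y)$.

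For the inequality, it suffices to show that this choice maximizes $\sum_l4^{-l}x_l\pm4^{-p}x_p$ for each sign. Put $v_p(x)=(1\pm1)4^{-p}x$ and $v_l(x)=4^{-l}x+v_{l+1}(\Delta(x))$. By backward induction, the slopes of $v_l$ lie in $[0,2\cdot4^{-l}]$. So each $v_l$ is nondecreasing, $v_l(x_l)$ is the largest possible sum of the terms from $l$ on, and it is optimal to take each $x_l$ as large as allowed. \qed

\section{Proof of Lemma~\ref{Phi}}\label{app:Phi}
The function $\Psi(Z)=F(Z)+2\sum_id_i^2(Z_i^2-Z_i)$ is the sum of the pieces
$$\mu d_0^2\Big(G_\alpha(16Z-8\cdot\one)+256\lambda_\alpha\sum_{i:\,\alpha\ni i}Z_i^2\Big)\quad\mbox{and}\quad d_i^2\big((1-\gamma_i)Z_i^2-Z_i+\dist(Z_i,U)^2\big),$$
where $\gamma_i=256\mu\sum_{\alpha\ni i}\lambda_\alpha/w_i\le4/5$. Each piece has at most seven variables. On the unit box it is strongly convex with modulus $L$ and has a $10L$-Lipschitz gradient. Here $L=256\mu d_0^2\lambda_\alpha$ for the first kind and $L=\frac25d_i^2$ for the second. The moduli of the pieces containing $Z_i$ sum to at most $2d_i^2$.

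Replace each piece by the maximum of its tangent planes at the points of a grid of mesh $h=1/\lceil360/\tau\rceil$. There are polynomially many planes. Suppose the plane at $Z'$ is active at $Z$. Comparing it with the plane at a nearest grid point gives $\frac L2\|Z-Z'\|^2\le5L\cdot7h^2$. So its slope differs from the gradient of the piece at $Z$ by at most $90Lh$. Hence the sum $\tilde\Psi$ of these maxima is representable, and each of its subgradients at $Z\in[0,1]^N$ has entries
$$d_i^2(4Z_i-2+e_i)\quad\mbox{with}\quad|e_i-e_i(Z)|\le180h\le\tau/2 .$$
In particular $|e_i|\le1/4$.

Next let $d$ be the largest power of two with $4d\le\epsilon_1$, and put ${\rm sq}(x)=16I_d((x+2)/4)-4x-4$ on $[-2,2]$. This function is representable by Lemma~\ref{saw}. It interpolates $x^2$ with mesh $4d$, so its subgradients at $x\in[-1,1]$ are within $\epsilon_1$ of $2x$. With $Z_i=\frac1R\sum_\nu\zeta_{i\nu}$, define
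$$\Phi(\zeta)=2\sum_{i,\nu}d_i^2\,{\rm sq}(\zeta_{i\nu}-Z_i)+R\,\tilde\Psi(Z)-\mbox{const},$$
where the constant makes $\Phi(0)=0$. Since $\sum_\nu(\zeta_{i\nu}-Z_i)=0$, the first sum contributes $4d_i^2(\zeta_{i\nu}-Z_i)$ to $\lambda_{i\nu}$, with an error of at most $4d_i^2\epsilon_1$. The second term contributes $d_i^2(4Z_i-2+e_i)$. Adding them gives \eqref{lambda}. \qed

\end{document}
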